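\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\newcommand{\om}{\Omega}\newcommand{\pa}{\partial}\newcommand{\va}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}\newcommand{\na}{\nabla}\newcommand{\ol}{\overline}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Ss}{\mathbb{S}}
\newcommand{\MM}{\mathbb{M}}\newcommand{\DD}{\mathbb{D}}\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\sg}{\sigma}\newcommand{\Ga}{\Gamma}\newcommand{\tN}{\widetilde{\mathcal{N}}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Conv}{Conv}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
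\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}

\title[Ginzburg--Landau minimizers with an arbitrary vacuum manifold]{Three-Dimensional Ginzburg--Landau Minimizers with an Arbitrary Vacuum Manifold:\\ Compactness and Energy Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider global minimizers of a Ginzburg--Landau-type functional on a strictly convex domain of $\R^3$, with finitely many topological singularities prescribed on the boundary. The compact vacuum manifold is arbitrary, so its fundamental group may be infinite and non-Abelian. We prove that the potential energy and the weak $L^2$ norm of the gradient stay bounded, and that subsequences converge to a minimizing harmonic map away from a finite network solving the homotopical Plateau problem. We also determine the minimal energy up to a bounded error: it is a finite linear combination of $|\log\va|$ and its iterated logarithms. The second coefficient comes from a second variational problem, posed among the solutions of the Plateau problem. An example shows that a term $\log\log|\log\va|$ does occur.
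\end{abstract}

\subjclass[2020]{35Q56, 49Q20, 58E20}
\keywords{Ginzburg--Landau-type functional, non-Abelian line defect, energy expansion, homotopical Plateau problem, traveling salesman theorem}
\maketitle

\section{Introduction}

\subsection{Background and problem setting}

Let $f:\R^m\to[0,+\infty)$ be a smooth potential whose zero set $\cN$, the vacuum manifold, is a compact connected submanifold without boundary. This paper concerns the behavior, as $\va\to0^+$, of the minimizers of
\begin{equation}
E_\va(u,\om):=\int_\om e_\va(u)\ud x,\qquad e_\va(u):=\frac12|\na u|^2+\frac1{\va^2}f(u).\tag{GL${}_\va$}\label{GL}
\end{equation}

In two dimensions, the theory of Bethuel, Brezis, and H\'elein \cite{BBH94} for $\cN=\Ss^1$ has been extended to every $\cN$ by Monteil, Rodiac, and Van Schaftingen \cite{MRS21,MRS22}. The minimal energy is a multiple of $|\log\va|$ up to a bounded error, and minimizers subconverge to a harmonic map away from finitely many points.

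In three dimensions, convergence of minimizers with line defects has been obtained along two separate routes. For $\cN=\Ss^1$, the work of Rivi\`ere \cite{Riv96} and Lin and Rivi\`ere \cite{LR99}, continued in \cite{BBO01,BBM04}, uses the linear structure of the phase. When $\pi_1(\cN)$ is finite, one uses instead the compactness of the universal cover. This was done for Landau--de Gennes models by Canevari \cite{Can17} and Wang and Zhang \cite{WZ24}, for $p$-harmonic maps by Bulanyi, Van Schaftingen, and Van Vaerenbergh \cite{BSV25}, and for \eqref{GL} by Canevari, Fu, and Wang \cite{CFW26a,CFW26b}. For Abelian $\pi_1(\cN)$, the leading order of the energy is described by $\Ga$-convergence \cite{ABO05,CO21}. None of these results applies to the Klein bottle or to a surface of genus two. Infinite non-Abelian groups also arise for ordered media with broken translational symmetry \cite{Mer79}.

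Our starting point is \cite{CFW26b}, which treats the Dirichlet problem on convex domains for finite $\pi_1(\cN)$. We remove the topological hypothesis, and we compute all the divergent terms of the minimal energy. Throughout the paper, $\om\subset\R^3$ is a bounded, strictly convex $C^{2,1}$ domain, and $f$ satisfies the remaining hypotheses of \cite{CFW26b}.
\begin{enumerate}[label=(H\arabic*)]
\item $\liminf_{|y|\to\infty}f(y)>0$.
\item $y\cdot Df(y)\geq0$ when $|y|$ is large.
\item At each point of $\cN$, the Hessian of $f$ is positive definite on the normal space.
\end{enumerate}

\begin{defn}[Boundary data]\label{data}
We fix a non-empty finite set $\cA\subset\pa\om$ and a map $g\in C^2(\pa\om\setminus\cA,\cN)$ that is homotopically non-trivial on small loops around each point of $\cA$. The data $g_\va\in C^2(\pa\om,\R^m)$, $\va\in(0,1)$, agree with $g$ where $\dist(\cdot,\cA)\geq\va$, and satisfy
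\[
|D^jg_\va(x)|\leq M_0\max\{\dist(x,\cA),\va\}^{-j}\quad\text{for }j\in\{0,1,2\}.
\]
We denote by $u_\va$ a global minimizer of \eqref{GL} with trace $g_\va$, and we set $\cE(\va):=E_\va(u_\va,\om)$.
\end{defn}

These are conditions (1)--(3) of \cite[Definition 1.1]{CFW26b}; the fourth condition there is not needed.

Set $G:=\pi_1(\cN)$. A \emph{charge} is a free homotopy class of loops in $\cN$, that is, a conjugacy class of $G$. For a charge $\sg$, let $E_{\min}(\sg)$ be the least value of $\frac12\int_{\Ss^1}|\gamma'|^2$ over $\gamma\in\sg$. Let $|\sg|_*$ be the least value of $\sum_jE_{\min}(\sg_j)$ over all ways of writing an element of $\sg$ as a product of elements of classes $\sg_j$.

\begin{defn}[Networks]\label{network}
A \emph{network} $\Ga$ consists of a finite union $S$ of closed segments, with $\cA\subset S\subset\ol\om$, and a homomorphism $\pi_1(\ol\om\setminus S)\to G$ that agrees with $g_*$ on loops in $\pa\om\setminus S$. We divide $S$ into edges $e$ that meet only at their endpoints. The image of a meridian of $e$ is a charge $\sg_e$, defined up to orientation. With $|e|$ the length of $e$, set
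\[
\MM(\Ga):=\sum_e|\sg_e|_*\,|e|,\qquad\DD(\Ga):=\sum_e\bigl(E_{\min}(\sg_e)-|\sg_e|_*\bigr)|e|.
\]
Let $\MM_*:=\inf_\Ga\MM(\Ga)$. We call $\Ga$ \emph{minimal} if $\MM(\Ga)=\MM_*$, and we let $\DD_*$ be the infimum of $\DD$ over the minimal networks.
\end{defn}

An $H^1$ map from a ball to $\cN$ lifts to the universal cover \cite{BC07}. Hence every admissible competitor for the homotopical Plateau problem of \cite{CFW26b} defines a network with the same charges.

Our first theorem gives uniform estimates and compactness for every vacuum manifold.

\begin{mainthm}\label{thmA}
There is $C>0$ such that, for any $\va\in(0,1)$,
\begin{equation}
\frac1{\va^2}\int_\om f(u_\va)\ud x+\sup_{t>0}\,t^2\bigl|\{x\in\om:|\na u_\va(x)|>t\}\bigr|\leq C.\label{uniform}
\end{equation}
Moreover, any sequence $\va_n\to0^+$ has a subsequence for which there are a minimal network $\Ga_*$, with graph $S_*$ and non-trivial charges $\sg_e$, and a map $u_*$ with the following properties.
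\begin{enumerate}
\item $S_*\subset\Conv(\cA)$. At each vertex outside $\cA$, the outgoing unit directions $\tau_e$ satisfy $\sum_e|\sg_e|_*\tau_e=0$. As measures on $\ol\om$,
\[
\frac{e_{\va_n}(u_{\va_n})}{|\log\va_n|}\ud x\rightharpoonup^*\sum_e|\sg_e|_*\,\HH^1\llcorner e.
\]
\item For any neighborhood $V$ of $S_*$, we have $\sup_nE_{\va_n}(u_{\va_n},\om\setminus V)<+\infty$.
\item $u_{\va_n}\to u_*$ strongly in $H^1_{\mathrm{loc}}(\om\setminus S_*)$ and in $W^{1,q}(\om)$ for any $q<2$. The map $u_*$ belongs to $H^1_{\mathrm{loc}}(\ol\om\setminus S_*,\cN)$, has trace $g$, and is a locally minimizing harmonic map in $\om\setminus S_*$.
\item Away from a locally finite subset $S_0$ of $\om\setminus S_*$, the map $u_*$ is smooth and the convergence is locally uniform. The class of $u_*$ on a meridian of $e$ avoiding $S_0$ is $\sg_e$.
\end{enumerate}
\end{mainthm}

The second theorem describes the minimal energy. Set $L=L_1:=|\log\va|$ and $L_{j+1}:=\log L_j$.

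\begin{mainthm}\label{thmB}
There are an integer $N\geq2$ and constants $c_j\geq0$ such that, as $\va\to0^+$,
\[
\cE(\va)=\MM_*|\log\va|+\frac{\DD_*}2\log|\log\va|+\sum_{j=3}^Nc_jL_j+O(1).
\]
The coefficients $c_3,\dots,c_N$ all vanish if and only if the infimum $\DD_*$ is attained.
\end{mainthm}

The last theorem shows that the second term selects the limiting network, and that the later terms cannot be omitted.

\begin{mainthm}\label{thmC}
The following properties hold.
\begin{enumerate}
\item If $\DD_*$ is attained, then every limit $\Ga_*$ in Theorem \ref{thmA} satisfies $\DD(\Ga_*)=\DD_*$.
\item There are a vacuum manifold diffeomorphic to $\mathbb T^2\times\Ss^2$, a ball $\om$, and boundary data with four singularities such that
\[
\cE(\va)=12|\log\va|+4\log\log|\log\va|+O(1).
\]
\end{enumerate}
\end{mainthm}

\begin{rem}
Let us compare these statements with earlier ones.
\begin{enumerate}
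\item For finite $G$, Theorem \ref{thmA} is proved in \cite{CFW26b}, with $W^{1,q}$ bounds for $q<2$ in place of the endpoint bound in \eqref{uniform}. To our knowledge, Theorems \ref{thmB} and \ref{thmC}(1) are new in this generality also for finite $G$ and for $\cN=\Ss^1$.
\item For $\cN=\Ss^1$, the minimal networks are the finitely many minimal connections, and $\DD=\pi\sum_e|d_e|(|d_e|-1)|e|$, where $d_e$ is the degree around $e$. For instance, put the degrees $2,-2,2,-2$ at consecutive corners of a square. There are three minimal connections, and only the full boundary of the square can be a limit.
\item The $\log|\log\va|$ term reflects the splitting of an edge into filaments at mutual distance $|\log\va|^{-1/2}$. Contreras and Jerrard \cite{CJ17} derived it for the complex model in a cylinder, for filaments that enter and leave at that distance from the axis, and they also found the next term. See \cite{RSS25} for the magnetic model.
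\item We do not identify the $O(1)$ term. Our arguments use global minimality, and we make no claim about the clearing-out property for local minimizers.
\end{enumerate}
\end{rem}

\begin{rem}
The proof replaces clearing-out by upper and lower bounds that match up to $O(1)$. It has two main ingredients.

The first is a three-dimensional substitute for the vortex-ball construction of Jerrard \cite{Jer99} and Sandier \cite{San98}. We attach a network to $u_\va$ at every dyadic scale, and we bound the energy from below by the sum of their masses. The errors are quadratic in the deviation of the defect set from a line, so the traveling salesman theorem \cite{Jon90,Oki92} makes them summable over all scales. No Jacobian or calibration is used. For the complex model, a quantitative construction with an error of order $\log|\log\va|$ is due to Rom\'an \cite{Rom19}.

The second is a stability theorem for the Plateau problem. A network of mass $\MM_*+t$ lies, after removal of small pieces, within $O(\sqrt t)$ of an exactly minimal one. The latter may degenerate at finitely many scales, and optimizing these scales produces the iterated logarithms.
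\end{rem}

\subsection{Organization of this paper}
Section \ref{SecPre} contains the operations on networks and the a priori estimates. Section \ref{SecPlateau} proves existence and stability for the Plateau problem. Sections \ref{SecUpper} and \ref{SecLower} give the upper and lower bounds. The main theorems are proved in Section \ref{SecProofs}.

\subsection{Notations and conventions}
\begin{itemize}
\item The constants $c,C>0$ may depend on $\om$, $f$, and the boundary data. Once a tower (Definition \ref{tower}) or a sequence has been fixed, they may also depend on it. They never depend on $\va$ or on the index $n$.
\item $X^d$ is the closed $d$-neighborhood of a set $X\subset\R^3$.
\item We assume $0\in\om$ and set $R:=\{ta:t\geq1,\ a\in\cA\}$. Outside $\om$, the maps $g$ and $u_\va$ are extended so as to be constant along rays from the origin. By convexity,
\begin{equation}
\dist(\cdot,R)\geq c\dist(\cdot,\cA)\ \text{ on }\ol\om,\qquad\dist(\cdot,\pa\om)\geq c\dist(\cdot,\cA)\ \text{ on }\Conv(\cA).\label{convex}
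\end{equation}
The second inequality uses strict convexity.
\item Around a segment $e$ we use cylindrical coordinates $(s,\vartheta,z)$, with $e=\{s=0,\ 0\leq z\leq|e|\}$. A pair $(s,z)$ is identified with a circle coaxial with $e$.
\end{itemize}

\section{Preliminaries}\label{SecPre}

\subsection{Charges}
The shortest loop in $\sg$ has length $(4\pi E_{\min}(\sg))^{1/2}$. By the Arzel\`a--Ascoli theorem, only finitely many charges have $E_{\min}$ below a given level. In particular, the minimum defining $|\sg|_*$ is attained.

Since $|\cdot|_*$ may be unbounded, we work with the \emph{weight}
\[
\theta(\sg):=\min\{|\sg|_*,\Lambda\},
\]
where $\Lambda$ will be fixed in Proposition \ref{existence}. As a function on $G$, the weight is subadditive and invariant under conjugation and inversion. It is at least some $c_0>0$ on non-trivial charges. Let $\Sigma$ be the set of finite sums of weights. Every bounded subset of $\Sigma$ is finite.

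\subsection{Operations on networks}
By a \emph{bundle} we mean a principal bundle with discrete group $G$. It assigns a charge to each loop in its base. If the loop bounds a perforated disk in the base, its weight is at most the sum of the weights of the holes. A continuous map $v$ into $\cN$ defines the bundle $v^*\tN$, where $\tN$ is the universal cover.

A network is equivalently a pair $(S,P)$, where $P$ is a bundle over $\R^3\setminus(S\cup R)$ that is isomorphic to $g^*\tN$ outside $\ol\om$. It suffices to check this condition on a large sphere, minus small disks around its intersection with $R$. We use four operations.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} \emph{Deletion.} The bundle extends across an edge with trivial charge and across an isolated point of $S\cup R$, so these may be deleted.
\item\label{N2} \emph{Isotopy.} We may move the vertices outside $\cA$ within $\ol\om$, as long as the graph stays embedded. We may also apply a smooth compactly supported flow that maps $\ol\om$ into itself and $R$ onto itself, and then inscribe fine polygons in the edges. The charges do not change.
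\item\label{N3} \emph{Coning.} Let $B$ be a closed ball centered in $\ol\om$ such that $B\cap R$ is empty or a radius, and $\pa B$ is transverse to $S$. We may replace $S\cap B$ by the radii ending in $S\cap\pa B$, and extend the bundle radially.
\item\label{N4} \emph{Collapse.} Let $M$ be a finite graph with $\cA\subset M\subset\ol\om$. Its \emph{size} is the least distance between two disjoint cells (vertices or closed edges). Suppose that $S\subset M^d$, where the ratio of $d$ to the size is small in terms of the angles of $M\cup R$. Then $(M\cup R)^d$ is a regular neighborhood, and the restriction of $P$ to its complement extends to $\R^3\setminus(M\cup R)$. We call the result the network \emph{induced} on $M$.
\end{enumerate}

\subsection{A priori estimates}
Let $\Pi$ be the nearest-point projection onto $\cN$. Fix $\delta_0>0$ such that $\Pi$ is smooth, and $f\geq c\dist(\cdot,\cN)^2$, on the $\delta_0$-neighborhood of $\cN$. Set
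\[
\ell=\ell(\va):=1+\frac1{\va^2}\int_\om f(u_\va)\ud x,\qquad\om^+:=\{x\in2\om:\dist(x,\om)\leq\dist(x,R)\}.
\]

\begin{lem}\label{apriori}
We have $|u_\va|+\va|\na u_\va|\leq C$ in $\om$, and
\begin{gather}
E_\va(u_\va,\om^+)\leq\cE(\va)+C,\label{collar}\\
\cE(2\va)\leq\cE(\va)-\tfrac34\ell(\va)+C\quad\text{for }\va<\tfrac12.\label{doubling}
\end{gather}
\end{lem}

\begin{proof}
The $L^\infty$ bound follows from (H2) by radial truncation. The gradient bound follows from elliptic estimates at scale $\va$ for $\va^2\Delta u_\va=Df(u_\va)$. In $2\om\setminus\om$ we have $e_\va(u_\va)\leq C\dist(\cdot,R)^{-2}$. On $\om^+$ this is at most $C\dist(\cdot,\cA)^{-2}$ by \eqref{convex}, which gives \eqref{collar}. For \eqref{doubling}, note that $E_{2\va}(u_\va,\om)=\cE(\va)-\frac34(\ell-1)$. The trace is corrected by adding a bounded, $C/\va$-Lipschitz extension of $g_{2\va}-g_\va$ supported in $\cA^{3\va}$, at a cost of at most $C\va$.
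\end{proof}

The comparison of $\va$ with $2\va$ is an idea of del Pino and Felmer \cite{dPF98}. We also need the following known result, which requires no assumption on $G$.

\begin{prop}[{\cite[Theorem 1.2 and Proposition B.1]{CL22}, \cite{SU82}}]\label{bounded}
Let $\va_n\to0^+$, and let $u_n$ be local minimizers of $E_{\va_n}$ in an open subset of $\R^3$, uniformly bounded and with locally bounded energies. A subsequence converges strongly in $H^1_{\mathrm{loc}}$ to a locally minimizing harmonic map into $\cN$. Away from a locally finite set, the limit is smooth and the convergence is locally uniform.
\end{prop}

\section{The homotopical Plateau problem}\label{SecPlateau}

For a network $\Ga$, set $\mu_\Ga:=\sum_e\theta(\sg_e)\HH^1\llcorner e$. Let $\MM_\Lambda$ be the infimum of the total mass of $\mu_\Ga$. We have $\MM_\Lambda\leq\MM_*<+\infty$, since the cone over $\cA$ with vertex $0$ is a network. The \emph{excess} of $\Ga$ is $t(\Ga):=\mu_\Ga(\R^3)-\MM_\Lambda$.

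A \emph{weighted graph} is a locally finite union of segments and half-lines $e$ with weights $\theta_e>0$. We identify it with the measure $\sum_e\theta_e\HH^1\llcorner e$. Its density and its tension at a point $p$ are
\[
\Theta(p):=\sum\theta_e,\qquad T(p):=\sum\theta_e\tau_e.
\]
The sums run over the edges leaving $p$, with unit directions $\tau_e$; an edge through $p$ counts as two. The graph is \emph{balanced at $p$} if $T(p)=0$. A \emph{balanced graph} is a compact weighted graph that contains $\cA$ and is balanced at all other points.

\subsection{Limits of almost minimal networks}
We call a network \emph{clean} if its charges are non-trivial and
\begin{equation}
\HH^1(S\cap B_r(x))\geq r/4\quad\text{for any }x\in S\text{ and }r<\dist(x,R).\label{clean}
\end{equation}
For $x\in\cA$ and $r\leq c$ the same bound is automatic. Indeed, the ray of $R$ at $x$ has non-trivial charge, so each small sphere about $x$ meets $S$.

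\begin{lem}\label{cleaning}
For any network $\Ga=(S,P)$ of excess $t$, there is a clean network $\Ga'=(S',P')$ with $S'\subset S$, $\mu_{\Ga'}\leq\mu_\Ga$, and $P'=P$ outside $S^{Ct}$.
\end{lem}

\begin{proof}
Apply \ref{N1}. If \eqref{clean} fails at $x$, take the first $r>0$ with $\HH^1(S\cap B_r(x))=r/4$. Some sphere $\pa B_s(x)$ with $s<r$ misses $S$, and $\HH^1(S\cap B_s(x))>s/4$. Remove $S\cap B_s(x)$ by \ref{N3}. The mass drops by at least $c_0s/4$, so $s\leq4t/c_0$. Each such step removes an edge, so the process ends.
\end{proof}

The next lemma rests on a comparison with cones and on the discreteness of $\Sigma$. Such a comparison is used at the points of $\cA$ in \cite[Section 6]{CFW26b}.

\begin{lem}\label{limits}
Let $\Ga_n$ be clean networks, and let $p_n\in\ol\om$ and $d_n>0$, with $t(\Ga_n)=o(d_n)$. Assume one of the following, and define the pinned points accordingly:
\begin{enumerate}[label=(\alph*)]
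\item $p_n=0$ and $d_n=1$; the points of $\cA$ are pinned;
\item $p_n=a\in\cA$ and $d_n\to0$; the origin is pinned;
\item $\dist(p_n,\pa\om)/d_n\to+\infty$; no point is pinned.
\end{enumerate}
Rescale the networks by $x\mapsto(x-p_n)/d_n$, keeping the weights, and suppose that their measures $\mu_n$ converge to a Radon measure $\mu$. Then $\mu$ is a weighted graph with densities in $\Sigma$. It contains the pinned points and is balanced at all other points. The rescaled graphs converge to it locally in the Hausdorff sense.
\end{lem}

\begin{proof}
The lower density bounds pass to the limit. They give the Hausdorff convergence and show that the pinned points belong to $\supp\mu$. Fix $x\in\supp\mu$ and points $x_n\to x$ of the rescaled graphs, with $x_n=x$ if $x$ is pinned. We use polar coordinates $(r,\xi)$ about $x_n$, and $\tau$ denotes the unit tangent.

For small $r$ outside a countable set, let $h_n(r)\in\Sigma$ be the total weight crossing $\pa B_r(x_n)$. By the coarea formula and \ref{N3},
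\[
\int_0^rh_n=\int_{B_r(x_n)}|\tau\cdot\xi|\ud\mu_n\leq\mu_n(B_r(x_n))\leq rh_n(r)+o(1).
\]
The function $\liminf_nh_n$ is finite a.e.\ and takes values in $\Sigma\cup\{+\infty\}$. Hence it attains its minimum $h$ at some radius $r_1$. Along a subsequence $h_n(r_1)=h$, and Fatou's lemma gives
\begin{equation}
\mu(B_r(x))=hr\ \text{ for }r\leq r_1,\qquad\int_{B_{r_1}(x_n)}(1-|\tau\cdot\xi|)\ud\mu_n\to0.\label{radial}
\end{equation}
Let $X=X(r,\xi)$ be a smooth field, compactly supported in $\{r<r_1\}$, whose forward flow is allowed in \ref{N2} for large $n$. This flow lowers the mass by at most $o(1)$. By \eqref{radial},
\begin{equation}
\int\xi\cdot\pa_rX\ud\mu\geq0.\label{variation}
\end{equation}

By convexity we may take $X=-\zeta(\xi)\phi(r)\xi$, with $0\leq\zeta\leq1$ and $0\leq\phi\in C_c^\infty(0,r_1)$. Thus $\int\zeta\phi'\ud\mu\leq0$, and the same holds for $1-\zeta$. The sum of these two integrals vanishes by \eqref{radial}, so both vanish. Hence $\mu=\mathrm dr\otimes\nu$ in $B_{r_1}(x)$ for a measure $\nu$ on $\Ss^2$. By \eqref{clean}, each point of $\supp\nu$ is an atom of mass at least $c_0/8$. So $\mu$ is a finite cone near $x$, with density $h\in\Sigma$.

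If $x$ is not pinned, take $X=\phi(r)v$, where $\phi\geq0$ has small support and equals $1$ near $0$. Here $v$ is arbitrary, unless $x$ lies on the boundary of the limiting domain, in which case $v$ must point strictly inward. Then \eqref{variation} gives $v\cdot T(x)\leq0$. The vector $T(x)$ is a limit of such vectors $v$, so $T(x)=0$.
\end{proof}

\subsection{Existence}
A balanced graph lies in $\Conv(\cA)$, because it cannot be balanced at an extreme point of its convex hull. For any smooth field $X$, it satisfies
\begin{equation}
\sum_e\theta_e\int_e\tau_e\cdot\pa_{\tau_e}X\ud\HH^1=-\sum_{a\in\cA}T(a)\cdot X(a).\label{firstvar}
\end{equation}
In particular, its mass is $-\sum_aT(a)\cdot a$.

\begin{prop}\label{existence}
Let $\Ga_n$ be clean networks with $t(\Ga_n)\to0$. A subsequence converges, as measures and in the Hausdorff sense, to a balanced graph $M$ of mass $\MM_\Lambda$. For large $n$, the network induced by $\Ga_n$ on $M$ has the weights of $M$.

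If $\Lambda$ is large enough, then $\MM_\Lambda=\MM_*$, and all weights of any balanced graph of mass $\MM_*$ are less than $\Lambda$.
\end{prop}

\begin{proof}
The convergence follows from Lemma \ref{limits}. Let $\sg_e^n$ be the induced charges. Slicing a thin cylinder around $e$ gives $\limsup_n\theta(\sg_e^n)\leq\theta_e$. Since $\Sigma$ is discrete, $\theta(\sg_e^n)\leq\theta_e$ for large $n$. The induced network has mass at least $\MM_\Lambda$, so equality holds for each $e$.

Now let $M$ be any balanced graph of mass at most $\MM_*$. In \eqref{firstvar}, take a field that equals the outer normal of $\om$ on $\cA$. Strict convexity gives $\sum_a\Theta(a)\leq C$. Next take $X=\zeta(x\cdot\tau_e)\tau_e$, where $\zeta$ is non-decreasing, takes values in $[0,1]$, and rises from $0$ to $1$ along $e$. This gives $\theta_e\leq C$, with $C$ independent of $\Lambda$. If $\Lambda>C$, the network induced above satisfies $\theta(\sg_e^n)=|\sg_e^n|_*$. Hence $\MM_*\leq\MM_\Lambda$.
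\end{proof}

From now on $\Lambda$ is fixed in this way. Minimal networks exist. Applying the proposition to a constant sequence, we see that each of them is a balanced graph once \ref{N1} has been performed.

\subsection{Stability}
Near a minimal network there may be others in which edges split into parallel strands and vertices open up. The next definition describes this.

\begin{defn}\label{tower}
Let $M$ be a balanced graph with a chosen finite vertex set containing $\cA$. A \emph{refinement} of $M$ consists of the following data.
\begin{itemize}
\item For each edge $e$, a finitely supported measure $\nu_e$ of mass $\theta_e$ on the plane $\tau_e^\perp$.
\item For each vertex $p$, a weighted graph $N_p$ with finitely many edges. It is balanced everywhere, except that if $p\in\cA$ it has a vertex at the origin where balance is not required. Outside a ball, it consists of the half-lines in the direction $\tau_e$ through the atoms of $\nu_e$, with their masses as weights, where $e$ runs over the edges leaving $p$.
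\end{itemize}
For small $w>0$, we obtain a graph $M[w]$ by joining the graphs $p+wN_p$ along their matching half-lines.

A \emph{tower} of height $k\geq0$ is a balanced graph $M_0$ of mass $\MM_*$ together with $k$ successive refinements. We call $w=(w_0,\dots,w_{k+1})$ \emph{admissible} if $w_0=1$ and $0<w_{i+1}\leq\kappa w_i$ for each $i$, where $\kappa>0$ is small and depends on the tower. We set $M_i(w):=M_{i-1}(w)[w_i]$ for $1\leq i\leq k$.
\end{defn}

A refinement involves only the directions and weights of the edges, and those of $M[w]$ do not depend on $w$. So the definition is consistent. By induction, the vertices and edge lengths of $M_i(w)$ are affine functions of $w_1,\dots,w_i$, its size is at least $cw_i$, and $M_i(w)\subset M_{i-1}(w)^{Cw_i}$. Summing the balance conditions in $N_a$, we see that a refinement preserves the tension at each $a\in\cA$. By \eqref{firstvar}, every $M_i(w)$ is a balanced graph of mass $\MM_*$.

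A tower is \emph{charged} if $M_k(w)$ carries a bundle such that the networks induced on all the $M_i(w)$ satisfy $|\sg_e|_*=\theta_e$. By \ref{N2}, it suffices to give the bundle for one admissible $w$, and the charges do not depend on $w$. All the $M_i(w)$ are then minimal networks.

\begin{thm}\label{stability}
Let $\Ga_n=(S_n,P_n)$ be clean networks with $t(\Ga_n)\leq\delta_n^2$, where $\delta_n\to0^+$. After passing to a subsequence, there are a tower and admissible parameters $w^n$ with the following properties.
\begin{enumerate}
\item $\Ga_n$ converges to $M_0$, and $w^n_{k+1}=\delta_n$.
\item For $0\leq i\leq k$, we have $w^n_{i+1}/w^n_i\to0$, and $S_n$ lies within $Cw^n_{i+1}$ of $M_i(w^n)$.
\item Each $\Ga_n$ induces a charged tower.
\end{enumerate}
\end{thm}

\begin{proof}
We build the tower one level at a time, passing to subsequences freely. Write $d_n(w):=\max_{S_n}\dist(\cdot,M_k(w))$. Suppose that we have a tower of height $k$ and parameters $w_0^n\gg\dots\gg w_k^n\gg\delta_n$ such that $d_n(w^n)=o(w_k^n)$ and property (3) holds. Proposition \ref{existence} provides this for $k=0$.

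\smallskip
\noindent\textbf{Step 1. Adjusting the parameters.}
Choose $\eta_n\to0^+$ with $d_n(w^n)=o(\eta_nw_k^n)$. Replace $(w_1^n,\dots,w_k^n)$ by a minimizer of $d_n(w)+\eta_n|w-w^n|$ over $|w-w^n|\leq w_k^n/2$. This moves the parameters by $o(w_k^n)$ and preserves our hypotheses. With $d_n:=d_n(w^n)$, we now have
\begin{equation}
d_n(w')\geq(1-o(1))d_n\quad\text{whenever }|w'-w^n|=O(d_n).\label{ekeland}
\end{equation}
If $d_n=O(\delta_n)$ along a subsequence, the theorem is proved. Otherwise $t(\Ga_n)=o(d_n^2)$. In the next two steps we drop the index $n$, and we write $M=M_k(w)$, $\mu=\mu_\Ga$, and $t=t(\Ga)$.

\smallskip
\noindent\textbf{Step 2. Localization of the excess.}
Around each edge $e$ of $M$, take the cylinder $Z_e$ of radius $2d$, cut at distance $Cd$ from both ends. For large $C$, it avoids the $2d$-neighborhoods of $R$ and of the other edges. The total weight $h_e(z)\in\Sigma$ on a generic cross-section is at least $\theta_e$, and $\sum_e\int(h_e-\theta_e)\ud z\leq t+Cd$. Since $\Sigma$ is discrete, we can shorten $Z_e$ by $O(d)$ at each end so that $S$ crosses both bases transversally with $h_e=\theta_e$.

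Let $z_{p,e}$ be the distance from an endpoint $p$ of $e$ to $Z_e$. Outside the cylinders, $S$ consists of pieces $J_p\subset B_{Cd}(p)$, one for each vertex. Set
\[
t_e:=\mu(Z_e)-\theta_e|e\cap Z_e|\geq0,\qquad t_p:=\mu(J_p)-\sum_{e\ni p}\theta_ez_{p,e}.
\]
These numbers add up to $t$. We claim that $t_p\geq0$.

Form a new graph as follows. Keep $J_p$. For each $e\ni p$, join the points of $S$ on the near base of $Z_e$ to the midpoint of $e$. Beyond these midpoints, use $M$. This graph carries a bundle. We keep $P$ around $J_p$ and outside $(M\cup R)^{2d}$. In each half-cylinder, the complement of the graph is the product of the punctured base with an interval, and we extend the bundle from the base. Along the rest of $M$ we use \ref{N4}.

Now contract $J_p$ toward $p$ by a factor $\lambda\in(0,1]$, keeping the midpoints fixed and the joining segments straight. This is an isotopy. The joining segments for $e$ have total weight $\theta_e$, so the mass becomes $\MM_*+\lambda t_p+O(\lambda^2)$. Letting $\lambda\to0$ with $n$ fixed proves the claim. Consequently $0\leq t_e,t_p\leq t$.

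\smallskip
\noindent\textbf{Step 3. The next refinement.}
By the coarea formula, $\int_{Z_e}(1-|\tau\cdot\tau_e|)\ud\mu\leq t$. By the Cauchy--Schwarz inequality, the projection of $S\cap Z_e$ onto $\tau_e^\perp$ has length at most $C\sqrt t=o(d)$. Enclose each of its components in an open disk, and merge disks whose closures meet. We obtain disjoint disks of total radius $o(d)$ that cover the projection.

The boundary of each disk has a charge independent of the height. Call the disk \emph{active} if this charge is non-trivial. The weights of the active disks add up to at least $\theta_e$ by subadditivity, and to at most $\theta_e$ because $h_e=\theta_e$ on a base. Above an active disk, each generic cross-section carries at least the weight of that disk. This accounts for all of $\mu\llcorner Z_e$ except a mass $t_e\leq t$. By \eqref{clean}, every point of $S\cap Z_e$ is within $Ct$ of a base or of the cylinder above an active disk.

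There are at most $\theta_e/c_0$ active disks. We may assume that their weights are constant and that their centers, divided by $d$, converge. This defines $\nu_e$. The measures rescaled by $d$ about a vertex $p$ are locally bounded, because $t_e,t_p\leq t$. Lemma \ref{limits} applies to them: for $p\notin\cA$, we have $\dist(p,\pa\om)\geq cw_k$ by \eqref{convex}. Its limit $N_p$ has the half-lines prescribed by the $\nu_e$. We have found a refinement such that
\begin{equation}
S\text{ lies within }o(d)\text{ of }M[d].\label{closer}
\end{equation}
Every edge of $M[d]$ appears in some $N_p$, and $M[d]$ has mass $\MM_*$. The slicing argument of Proposition \ref{existence} therefore shows that the induced network has the weights of $M[d]$. Our hypotheses now hold at height $k+1$, with $w_{k+1}:=d$.

\smallskip
\noindent\textbf{Step 4. Termination.}
If a weighted graph is balanced away from $x$, then its mass in $B_r(x)$ divided by $r$ is non-decreasing, and it is constant only for a cone with vertex $x$ \cite{AA76}. For $N_p$, this ratio tends to $\Theta(p)$ as $r\to+\infty$. Let $C_p$ be the tangent cone of $M$ at $p$. If $p\in\cA$, either $N_p=C_p$, or the density of $N_p$ at the origin is less than $\Theta(p)$. If $p\notin\cA$, either $N_p$ is a translate of $C_p$, or all its densities are less than $\Theta(p)$. When $N_p$ is a translate of $C_p$, we give it a single vertex.

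Suppose that the construction never stops. All densities lie in $\Sigma$, so those at $\cA$ are eventually constant. From then on, each vertex is either translated or replaced by finitely many vertices of smaller density. By K\"onig's lemma, the second event happens finitely often. So eventually the vertex set $V$ is fixed, and each refinement only moves each vertex $p$ by $dx_p$, for some vector $x_p$.

The vector $(x_p)\in(\R^3)^V$ is not in the span of the derivatives of the vertex positions with respect to $w_1,\dots,w_k$. Otherwise $M[d]=M_k(w')$ with $|w'-w|=O(d)$, and \eqref{closer} would contradict \eqref{ekeland}. So the dimension of this span increases at every stage, which is impossible.
\end{proof}

\section{The upper bound}\label{SecUpper}

\subsection{Construction of competitors}
Fix a charged tower $\cT$ of height $k$. For admissible $w$, set
\[
\Phi(w):=\sum_{i=0}^k\DD(M_i(w))\log\frac{w_i}{w_{i+1}}.
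\]
Choose constants $1\ll A\ll B$, and decrease $\kappa$ so that $\kappa\ll B^{-2}$. For an edge $e$ of $M_i(w)$, write $\hat z:=\min\{z,|e|-z\}$ and define the \emph{shell} of $e$ as
\begin{equation}
\{Bw_{i+1}\leq s\leq w_i/B,\ \hat z\geq As\}.\label{shell}
\end{equation}
The shells are pairwise disjoint and lie in $\om$. On each of them, $\iint s^{-1}\ud s\ud z=|e|\log(w_i/w_{i+1})+O(1)$.

\begin{prop}\label{upper}
For any admissible $w$ with $w_{k+1}=L^{-1/2}$, we have $\cE(\va)\leq\MM_*L+\Phi(w)+C$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1. Reduction to homogeneous data.}
Near $a\in\cA$, use spherical coordinates $(r,\varphi,\vartheta)$, where $\varphi$ is the elevation above the tangent plane. The boundary is a graph $\varphi=\varphi_\pa(r,\vartheta)=O(r)$, and we write $g=g(r,\vartheta)$ on it. Choose $\varphi_0$ and then $r_0$ small, and set $U_a:=\ol\om\cap\{0<r\leq r_0,\ \varphi\leq\varphi_0\}$. Its points are at distance at least $cr$ from $\Conv(\cA)$.

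We shall build a map that equals $g(r_0,\vartheta)$ on each $U_a$ and $g$ on the rest of $\pa\om$. Afterwards we replace it on $U_a$ by
\[
g(r^{1-b}r_0^b,\vartheta),\qquad b:=\frac{\varphi-\varphi_\pa}{\varphi_0-\varphi_\pa}.
\]
This restores the trace $g$ and preserves the values on $\{r=r_0\}$ and $\{\varphi=\varphi_0\}$. The gradient is at most $C(1+\log(r_0/r))/r$, so the cost is bounded.

\smallskip
\noindent\textbf{Step 2. Decomposition.}
Let $d_i:=\dist(\cdot,M_i(w))$. In Steps 2 and 3 we replace $w_{k+1}$ by $0$, so that the last shells reach the edges. The complement of $M_k(w)\cup\bigcup_aU_a$ in $\ol\om$ consists of the shells and of the following pieces.
\begin{itemize}
\item The rest of $\{Bw_{i+1}\leq d_i\leq w_i/B\}$ has one \emph{conical piece} for each vertex $p$ of $M_i(w)$. It is a union of segments radial from $p$, one for each direction in a fixed sphere with caps removed.
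\item For $i<k$, each edge of $M_i(w)$ has a \emph{sleeve} $\{s\leq Bw_{i+1},\ \hat z\geq ABw_{i+1},\ d_{i+1}\geq w_{i+1}/B\}$. It is the product of an interval with a fixed perforated disk scaled by $w_{i+1}$.
\item For $i<k$, the rest of $\{d_i\leq Bw_{i+1},\ d_{i+1}\geq w_{i+1}/B\}$ has one \emph{block} $p+w_{i+1}Q_p$ for each vertex $p$ of $M_i(w)$, where $Q_p$ is a fixed compact set.
\item The set $\{d_0\geq1/B\}$ is one more block, independent of $w$.
\end{itemize}

\smallskip
\noindent\textbf{Step 3. An $\cN$-valued map.}
Work first with one reference value of $w$, and let $P$ be the bundle of the tower. A map $v$ together with an isomorphism $v^*\tN\cong P$ is the same as a section of the flat bundle $P\times_G\tN$. Its fiber is simply connected, so Lipschitz sections extend over cells of dimension at most two. Over a three-dimensional cell they have a homogeneous extension, which belongs to $H^1$.

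The section is given on $\pa\om$ and on the $U_a$. On the shell of $e$, take $v=\gamma_e(\vartheta)$, where $\gamma_e$ is a shortest loop in $\sg_e$ with constant speed. On a conical piece, extend the section from the boundary circles to one cross-section, and make it constant along the radial segments. On a sleeve, do the same along the direction of the edge. These choices agree on the common boundaries. The resulting section extends to a Lipschitz section near the boundary of each block. We complete it inside the block on a fine cubical grid.

For any other admissible $w$, use the same maps on the corresponding pieces, translated and rescaled. They still agree on the common boundaries. The sleeves, conical pieces, and blocks have bounded energy. In the shell of $e$, the energy is $E_{\min}(\sg_e)s^{-1}\ud s\ud z$.

\smallskip
\noindent\textbf{Step 4. The cores.}
Set $\delta:=L^{-1/2}$, and let $e$ be an edge of $M_k(w)$. Choose classes $\sg_j$ that realize $|\sg_e|_*$. There is a Lipschitz map from a perforated unit disk to $\cN$ that equals $\gamma_e$ on the outer circle and a shortest loop of $\sg_j$ on the $j$-th hole. Extend it homogeneously into the holes, and cut it off linearly within distance $\va/\delta$ of their centers. We obtain a bounded map $\phi$ on the unit disk with $E_{\va/\delta}(\phi)\leq|\sg_e|_*\log(\delta/\va)+C$.

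Let $h(z):=\delta\hat z/\diam\om\leq\delta$. In $\{s\leq h(z)\}$, replace $v$ by $\phi(s\mathrm e^{\mathrm i\vartheta}/h(z))$. The derivative in $z$ contributes at most $C\delta^2L=C$. Since $\log\hat z$ is integrable, the energy in the extended shell of $e$ is at most
\[
|e|\Bigl(E_{\min}(\sg_e)\log\frac{w_k}\delta+|\sg_e|_*\log\frac\delta\va\Bigr)+C.
\]
At level $i$ we have $\sum_eE_{\min}(\sg_e)|e|=\MM_*+\DD(M_i(w))$. Hence the total energy is at most $\MM_*L+\Phi(w)+C$.

Finally, the energy of this map in $\cA^{2\va}$ is $O(\va L^2)$. There we interpolate with a bounded, $C/\va$-Lipschitz extension of $g_\va$. This gives the trace $g_\va$ at a cost $o(1)$.
\end{proof}

\subsection{Optimization of the scales}
For small $\va$, define
\[
F_\cT(\va):=\MM_*L+\min\{\Phi(w):w\text{ admissible},\ w_{k+1}=L^{-1/2}\}.
\]

\begin{lem}\label{logs}
We have $F_\cT=\MM_*L+\sum_{j=2}^Nc_jL_j+O(1)$ for some $N$ and some $c_j\geq0$, with $c_2\geq\DD_*/2$. If $c_j=0$ for all $j\geq3$, then $2c_2=\DD(\Ga)$ for some minimal network $\Ga$.
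\end{lem}

\begin{proof}
Write $w_i=\kappa^iW_i$ and $y_i:=\log(W_i/W_{i+1})\geq0$, so that $W_i=\exp(-y_0-\dots-y_{i-1})$. Since $\DD(M_i(w))$ is affine in $W_1,\dots,W_i$, it has the form
\[
D_i(y)=\sum_{p<i}D_{ip}(W_p-W_{p+1})+D_{ii}W_i.
\]
Each $D_{ii}$ is the value of $\DD$ on a minimal network, and each $D_{ip}$ is a limit of such values. Up to a bounded error, $\Phi(w)$ equals $\Psi(y):=\sum_iy_iD_i(y)$. The constraint is $\sum_iy_i=\frac12\log L-C$.

For an arbitrary triangular array $(D_{ip})$, let $\phi(Y)$ be the minimum of $\Psi$ under $\sum_iy_i=Y$. It suffices to prove that
\[
\phi(Y)=b_0Y+b_1\log Y+b_2\log\log Y+\dots+O(1)\quad\text{as }Y\to+\infty,
\]
with finitely many terms, where $b_0=\min D_{ip}$, the other $b_j$ are nonnegative, and they all vanish only if $b_0$ is a diagonal entry. We argue by induction on the size of the array.

Subtracting a constant from all entries, we assume $b_0=0$. If a diagonal entry vanishes, then $\phi=0$. Otherwise, let $I_i:=\{p<i:D_{ip}=0\}$. If $I_i\neq\emptyset$, restricting to vectors $y$ supported in $I_i$ gives the same problem for a smaller array, with nonnegative entries and positive diagonal. Let $\phi_i$ be its minimum. By induction, $\phi_i$ has an expansion with nonnegative coefficients, not all zero. It remains to show that
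\begin{equation}
\phi(Y)=\min_i\phi_i(\log Y)+O(1).\label{recursion}
\end{equation}
For the upper bound, take a minimizer for $\phi_i(\log Y)$ and set $y_i:=Y-\log Y$. Then $D_i(y)=D_{ii}/Y$.

For the lower bound, let $y$ be optimal, so that $\Psi(y)\leq C\log Y$. Choose $i$ with $y_i\geq Y/(k+1)$, and set $\xi:=1+YD_i(y)\leq C\log Y$. For $\eta:=C\xi/Y$ with $C$ large, we have
\[
W_i\leq\eta<1,\qquad W_p-W_{p+1}\leq\eta/2\quad\text{for }p<i,\ p\notin I_i.
\]
Define $y'$ by $W_p':=\max\{W_p,\eta\}$. Then $y'_p=0$ for $p\geq i$, the sum of $y'$ is $\log(1/\eta)$, and
\[
\Psi(y)\geq\Psi(y')+(\xi-1)/(k+1).
\]
For $p\notin I_i$ we have $y_p'\leq\eta/W_p'\leq1$. Setting these components to zero changes each $W'_l$ by at most $C\eta$. Hence it increases $\Psi$ by at most $C\eta\log(1/\eta)\leq C$. The new vector is supported in $I_i$, and its sum is $\log Y+O(1+\log\xi)$. In particular, $I_i\neq\emptyset$. By the expansion of $\phi_i$,
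\[
\Psi(y)\geq\phi_i(\log Y)-C(1+\log\xi)+(\xi-1)/(k+1)\geq\phi_i(\log Y)-C.
\]
This proves \eqref{recursion}.
\end{proof}

\section{The lower bound}\label{SecLower}

In this section $u=u_\va$. We do not yet know that $\ell$ is bounded, so we keep all error terms linear in $\ell$.

\subsection{The defect set}
We separate the set where $u$ is far from $\cN$ into a connected part of finite length and small pieces that can be removed topologically.

\begin{lem}\label{core}
There are a compact connected set $K_0$ with $\cA\subset K_0\subset\ol\om$, finitely many compact convex sets $H_j\subset\ol\om$, and a bundle $P$ over $\R^3\setminus K^\va$, where $K:=K_0\cup R$, with the following properties.
\begin{enumerate}
\item $\HH^1(K_0)+\sum_j\diam H_j\leq C\ell$, and $\dist(H_j,K)\geq c\diam H_j$.
\item $P=g^*\tN$ outside $\ol\om$.
\item On $2\om\setminus(K^{2\va}\cup\bigcup_jH_j)$, we have $\dist(u,\cN)<\delta_0$ and $P=(\Pi\circ u)^*\tN$.
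\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{apriori}, the set $\ol\om\cap\{\dist(u,\cN)\geq\delta_0\}$ is covered by at most $C\ell/\va$ sets $\ol B_\va(x)\cap\ol\om$ with $x\in\ol\om$. We call them \emph{clusters}, and we merge them in two stages.

For a compact connected set $Q$, let $\mathsf w(Q)$ be the mean over $\xi\in\Ss^2$ of the length of the interval $\xi\cdot Q$. It is comparable to $\diam Q$. Suppose that two clusters satisfy $\diam Q\leq\diam Q'$ and that there is $p\in Q'\cap\Conv(Q)$. By Carath\'eodory's theorem, $p$ is a convex combination of points of $Q$ in which some point $x$ has coefficient at least $\frac14$. Replace the two clusters by $Q'':=Q\cup Q'\cup[p,x]$. The points $p\pm\frac14(x-p)$ lie in $\Conv(Q)$, and $Q'$ contains a point $p'$ with $|p'-p|\geq\frac12|x-p|$. So the intervals $\xi\cdot Q$ and $\xi\cdot Q'$ overlap by at least $\min\{\frac14|\xi\cdot(x-p)|,|\xi\cdot(p'-p)|\}$. Their union is $\xi\cdot Q''$. Averaging, we obtain
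\[
\mathsf w(Q'')\leq\mathsf w(Q)+\mathsf w(Q')-c|x-p|.
\]
Repeat as long as possible. The added segments have total length at most $C\ell$, and the final diameters add up to at most $C\ell$.

Next, start from the connected set $X:=\bigcup_{a\in\cA}([0,a]\cup(\ol B_\va(a)\cap\ol\om))$. As long as some cluster $Q$ satisfies $\dist(Q,X)\leq3\diam Q$, add it to $X$ together with a shortest connecting segment. Let $Q_j$ be the remaining clusters, ordered by increasing diameter, and let $H_j:=\Conv(Q_j)$. Then $\dist(H_j,X)\geq2\diam H_j\geq2\va$.

The connected set $X$ is covered by $C\ell/\va$ closed balls of radius $\va$ centered in $X$, including those centered in $\cA$. Join the centers of intersecting balls along a spanning tree, and let $K_0$ be the union of these segments. Then $X\subset K_0^\va$ and $K_0\subset X^\va$. Property (1) follows from \eqref{convex}.

Use $\Pi\circ u$ in $\ol\om$ and $g$ outside to define a bundle off $X\cup R\cup\bigcup_jQ_j$. We remove the $Q_j$ in order. The convex set $H_j$ is disjoint from $X\cup R$ and from all later clusters. So it has a convex neighborhood $H$ such that the current bundle is defined on $H\setminus H_j$. This set is simply connected, and we redefine the bundle on $H_j$ as the trivial extension. The final bundle has properties (2) and (3).
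\end{proof}

Since $K_0$ is connected,
\begin{equation}
K^r\cap2\om\text{ is covered by }C\ell/r\text{ balls of radius }r,\quad\text{for any }r\leq1.\label{cover}
\end{equation}

\subsection{Test functions}
A circle in $2\om$ is \emph{free} if it avoids $K^{2\va}\cup\bigcup_jH_j$. On such a circle,
\[
|\na(\Pi\circ u)|\leq(1+C\dist(u,\cN))|\na u|\leq|\na u|+C_0\va e_\va(u)=:q.
\]
Let $\chi(s,z)\geq0$ vanish except on free coaxial circles whose charges satisfy $E_{\min}\geq E$. The integral of $q$ over each of them is at least $\sqrt{4\pi E}$. Therefore
\begin{equation}
\int q\sqrt{\frac E\pi}\,\frac\chi s\ud x\ \geq\ 2E\iint\chi\,\frac{\mathrm ds\ud z}s\ =\ \int\frac{E\chi}{\pi s^2}\ud x.\label{circle}
\end{equation}

A \emph{test function} is a measurable $\omega\geq0$ that vanishes outside $\om^+$ and satisfies $\omega\leq C/\dist(\cdot,K)$ and $C_0\va\omega\leq\frac14$. Its \emph{value} is
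\[
J(\omega):=\int\Bigl(q\omega-\frac12\omega^2\Bigr)\ud x.
\]
By \eqref{cover},
\begin{equation}
|\{\omega>t\}|\leq C\ell t^{-2}\quad\text{for any }t>0.\label{weak}
\end{equation}
As in the planar Lorentz estimates of Serfaty and Tice \cite{ST08}, we keep the remainder when completing the square.

\begin{lem}\label{square}
If a test function $\omega$ vanishes outside a measurable set $V\subset\om^+$, then
\[
E_\va(u,V)\geq J(\omega)+\frac14\int_V(|\na u|-\omega)^2\ud x-C\ell.
\]
\end{lem}

\begin{proof}
We have
\[
e_\va(u)=\va^{-2}f(u)+\tfrac12(|\na u|-\omega)^2+q\omega-\tfrac12\omega^2-C_0\va\omega\,e_\va(u).
\]
In the last term, use $e_\va(u)\leq\va^{-2}f(u)+(|\na u|-\omega)^2+\omega^2$. The first two contributions are absorbed because $C_0\va\omega\leq\frac14$. For the third, \eqref{weak} gives $\va\int\omega^3\leq C\ell\va\|\omega\|_{L^\infty}\leq C\ell$.
\end{proof}

\subsection{A network at every scale}
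A \emph{scale} is a number $r\in2^\Z\cap[A_0\va,r_0]$, where $A_0$ is a large constant and $r_0$ is a small one. The following proposition is the main analytic estimate.

\begin{prop}\label{scales}
For each scale $r$ there is a network $\Ga_r$ with the following properties.
\begin{enumerate}
\item Its graph lies in $K^{Cr}$, and it assigns the same charges as $P$ to loops in $2\om\setminus K^{Cr}$.
\item For any $\delta\leq r_0$ and any Borel set $U$, there is a test function $\omega_U$, vanishing outside $K^{3\delta}\cap U^{C\delta}$, such that
\[
J(\omega_U)\geq\log2\sum_{r\leq\delta}\mu_{\Ga_r}(U)-C\ell.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta>0$ be a small absolute constant, and take $A_0\geq1/\eta$.

\smallskip
\noindent\textbf{Step 1. Flatness.}
For each scale $r$, choose a maximal $r$-separated subset of $K$. For $x$ in this set, let $\beta(x,r)$ be the least $\beta$ such that $K\cap B_{100r}(x)$ lies within $\beta r$ of a line. It vanishes when $x$ is farther than $Cr$ from $\om$.

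The traveling salesman theorem \cite{Jon90,Oki92} states that any compact connected $E\subset\R^3$ satisfies $\sum_Q\beta_Q^2\diam Q\leq C\HH^1(E)$. Here $Q$ runs over the dyadic cubes, and $\beta_Q\diam Q$ is the radius of the thinnest cylinder containing $E\cap3Q$. Applied to $K\cap3\ol\om$, it gives
\begin{equation}
\sum_r\sum_x\beta(x,r)^2\,r\leq C\ell.\label{TST}
\end{equation}

\smallskip
\noindent\textbf{Step 2. The network.}
We use a dual skeleton, as in \cite{ABO05}, but for a decomposition adapted to $K$. Add to the separated set a maximal $r$-separated subset of $\{\dist(\cdot,K)\geq5r\}$. Call all these points \emph{sites}. Each Voronoi cell is a convex polytope contained in the closed ball of radius $6r$ about its site. For a face $F$ between sites $x$ and $x'$, choose a relatively interior point $y_F$, taking the midpoint of $[x,x']$ whenever possible. The arcs $[x,y_F]\cup[y_F,x']$ form the dual graph. Its complement deformation retracts onto the $1$-skeleton, by radial projection in the cells and then in the faces.

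Restrict $P$ to the closed edges of the skeleton that miss $K^\va$, extend it arbitrarily to the whole skeleton, and pull it back by the retraction. The arc dual to $F$ gets the charge of $\pa F$. If $F$ misses $K^\va$, this charge is trivial, and we delete the arc. Over the cells that miss $K^\va$, the new bundle is isomorphic to $P$.

If $F$ contains a point $z\in K^\va$, then its two sites are within $(1+\eta)r$ of $z$. So they belong to $K$, and their distance is between $r$ and $2(1+\eta)r$. For the dual arc $e$, set $\beta_e:=\beta(x,r)$, where $x$ is one of the two sites, and let $\theta_e$ be its weight. We call $e$ \emph{good} if $\beta_e\leq\eta$.

Let $e$ be good, and call the line through its sites its axis. The set $K^\va\cap B_{99r}(x)$ lies within $C\eta r$ of the axis. Hence $F\cap K^\va$ lies within $C\eta r$ of the midpoint of $[x,x']$. Any other site in $K\cap B_{99r}(x)$ is at distance at least $r$ from $x$ and $x'$, and is no closer to $z$ than they are. Therefore
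\begin{equation}
\text{its projection on the axis is at distance at least }(1-C\eta)r\text{ from }[x,x'].\label{consecutive}
\end{equation}
It follows that $F$ contains the disk of radius $r$ about the midpoint in the bisecting plane. Thus $e$ is the segment $[x,x']$. Moreover, $\pa F$ avoids $K^\va$ and winds once around the axis. So $P$ assigns the charge of $e$ to each coaxial circle with $r/2\leq s\leq2r$ and $-r\leq z\leq|e|+r$.

Far from $\om$, the remaining arcs are good and lie on $R$. So the graph is contained in $\lambda\ol\om\cup R$, with $\lambda=1+Cr$. Shrinking it by the factor $\lambda$ and intersecting with $\ol\om$, we obtain a network $\Ga_r$ with property (1).

Let $\cG$ be the family of good segments $e$, at all scales $r\leq\delta$, that lie in $U^{Cr}$ and satisfy $\dist(e,R)\geq6r$. An arc that is not good has length at most $12r$ and weight at most $\Lambda$, and each site belongs to boundedly many arcs. By \eqref{TST}, these arcs have total mass at most $C\ell$ over all scales. By \eqref{convex}, at each scale only boundedly many good segments meet both $\lambda\ol\om$ and $R^{6r}$. Hence
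\begin{equation}
\sum_{e\in\cG}\theta_e|e|\geq\sum_{r\leq\delta}\mu_{\Ga_r}(U)-C\ell.\label{goodmass}
\end{equation}

\smallskip
\noindent\textbf{Step 3. A partition of unity with quadratic error.}
Fix $0\leq\psi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\Z}\psi(2^js)=1$ for $s>0$. Fix an even function $0\leq\zeta\in C_c^\infty(-1,1)$ with integral one. For a segment $e$ at scale $r$, set
\[
\chi_e:=\psi\Bigl(\frac sr\Bigr)\,\frac1r\int_0^{|e|}\zeta\Bigl(\frac{z-z'}r\Bigr)\ud z',\qquad\text{so that}\qquad\iint\chi_e\,\frac{\mathrm ds\ud z}s=|e|\log2.
\]
For $e\in\cG$, the support of $\chi_e$ lies in $\om^+$, and $r/3\leq\dist(\cdot,K)\leq5r/2$ on it. Let $\chi:=\sum_{e\in\cG}\chi_e$. We claim that
\begin{equation}
\text{the mean of }\chi\text{ on any circle in }\supp\chi_e\text{ coaxial with }e\text{ is at most }1+C\beta_e^2.\label{mean}
\end{equation}

Fix such a circle. Only boundedly many segments $e'\in\cG$ contribute. They have scales $r'\in[r/4,4r]$, and their endpoints lie in $K\cap B_{30r}(x)$, hence within $C\beta_er$ of the axis of $e$. The mean of $\chi_{e'}$ on the circle is a smooth function of the endpoints of $e'$, with second derivatives at most $Cr^{-2}$. This function is invariant under the half-turn about the axis. So it is even in the transverse displacement of the pair of endpoints, and its Taylor expansion has no linear term. Thus, replacing $e'$ by its projection on the axis changes the mean by $O(\beta_e^2)$.

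By \eqref{consecutive}, the projections of distinct segments of the same scale $r'$ have disjoint interiors. Their functions therefore add up to at most $\psi(s/r')$. Summing over $r'$ proves \eqref{mean}.

\smallskip
\noindent\textbf{Step 4. The test function.}
Let $\tilde\chi_e$ equal $\chi_e$ on free circles and zero on the others. With $s_e$ the distance to the axis of $e$, set
\[
\omega_U:=\sum_{e\in\cG}\sqrt{\frac{\theta_e}\pi}\,\frac{\tilde\chi_e}{s_e},\qquad I_e:=\theta_e\iint\tilde\chi_e\,\frac{\mathrm ds\ud z}s\leq Cr.
\]
The supports have bounded overlap, so $\omega_U$ is a test function if $A_0$ is large. Since $\theta\leq E_{\min}$, estimate \eqref{circle} gives $\int q\omega_U\geq2\sum_eI_e$. By the Cauchy--Schwarz inequality, $\omega_U^2\leq\chi\sum_e\theta_e\tilde\chi_e/(\pi s_e^2)$. Integrating each term along its own circles and using \eqref{mean}, we get $\frac12\int\omega_U^2\leq\sum_e(1+C\beta_e^2)I_e$. By \eqref{TST},
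\[
J(\omega_U)\geq\sum_{e\in\cG}I_e-C\ell.
\]
If $H_j$ meets $\supp\chi_e$, then $r$ is comparable to $\dist(H_j,K)$, and $\diam H_j\leq Cr$. For a given $j$, this happens for boundedly many $e$. Each time, the circles meeting $H_j$ have measure at most $C(\diam H_j)^2/r\leq C\diam H_j$ for $s^{-1}\ud s\ud z$. Hence $\sum_eI_e\geq\log2\sum_e\theta_e|e|-C\ell$, and \eqref{goodmass} completes the proof.
\end{proof}

\subsection{The sharp lower bound}
Write $t_r:=t(\Ga_r)$. We now use the stability theorem to improve the estimate at large scales.

\begin{prop}\label{lower}
Let $\va_n\to0^+$ with $\ell(\va_n)=o(|\log\va_n|)$. Along a subsequence, whose index we omit, there are a fixed charged tower $\cT$, numbers $\delta\to0$, admissible parameters $\bar w$ with $\bar w_{k+1}=L^{-1/2}$ and $\bar w_{i+1}/\bar w_i\to0$, and test functions $\omega'$ with the following property. For any Borel set $U$,
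\begin{equation}
\begin{aligned}
\cE(\va)\geq{}&\MM_*L+\Phi(\bar w)+\frac12\sum_{r\leq\delta}t_r-\log2\sum_{r\leq\delta}\mu_{\Ga_r}(\R^3\setminus U)\\
&+\frac14\int_\om(|\na u|-\omega'-\omega_U)^2\ud x-C\ell.
\end{aligned}\label{master}
\end{equation}
The functions $\omega'$ are uniformly bounded outside any neighborhood of $M_0$. Taking $U=\R^3$, we have in particular $\cE(\va)\geq F_\cT(\va)-C\ell$.
\end{prop}

\begin{proof}
Proposition \ref{upper}, for a tower of height zero, gives $\cE(\va)\leq\MM_*L+C\log L$. By Proposition \ref{scales}, Lemma \ref{square}, and \eqref{collar}, we get $\sum_rt_r\leq C(\log L+\ell)=o(L)$. Let $r_*$ minimize $t_r$ among the scales $r\leq L^{-1/2}$, and set $\delta^2:=\max\{t_{r_*},L^{-1}\}$. Then
\begin{equation}
\delta^2L\leq1+C\sum_{r\leq\delta}t_r,\qquad\delta\to0.\label{delta}
\end{equation}
Let $\Ga_n$ be obtained from $\Ga_{r_*}$ by Lemma \ref{cleaning}. Its graph lies in $K^{C_1\delta}$, and it assigns the same charges as $P$ to loops in $2\om\setminus K^{C_1\delta}$, for some $C_1\geq3$.

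Theorem \ref{stability} gives a tower and parameters $w$ with $w_{k+1}=\delta$. Let $\sg_e^n$ be the charges induced by $\Ga_n$ on the edges of all levels. Since the values of $E_{\min}$ are well ordered, we may assume that each sequence $E_{\min}(\sg_e^n)$ is non-decreasing. Let $\cT$ be the tower charged by one fixed term of the sequence, and discard the earlier terms. Its charges satisfy $E_e:=E_{\min}(\sg_e)\leq E_{\min}(\sg_e^n)$.

Consider the shells \eqref{shell}, with $B$ larger than the constant in Theorem \ref{stability}(2). The network $\Ga_n$ assigns the non-trivial charge $\sg_e^n$ to each circle in the shell of $e$. In particular, the disk bounded by this circle meets $K^{C_1\delta}$, so $\dist(\cdot,K)\leq Cs$ on the shell. Discard the circles that meet $K^{C_1\delta}\cup\bigcup_jH_j$. Set $\omega':=\sqrt{E_e/\pi}\,s^{-1}$ on the remaining ones, and $\omega':=0$ elsewhere. For small $\va$, this is a test function, and it has the stated bound away from $M_0$.

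We estimate the discarded circles in the measure $s^{-1}\ud s\ud z$. Since $s\geq\delta$, each of the $C\ell/\delta$ balls given by \eqref{cover} accounts for at most $C\delta$. The set $H_j$ meets only circles with $s\geq c\diam H_j$, so it accounts for at most $C\diam H_j$. Thus
\begin{equation}
\text{the discarded circles have measure at most }C\ell.\label{discard}
\end{equation}
By \eqref{circle},
\[
J(\omega')\geq\sum_i\sum_{e\subset M_i(w)}E_e|e|\log\frac{w_i}{w_{i+1}}-C\ell=\MM_*\log\frac1\delta+\Phi(w)-C\ell.
\]
Proposition \ref{scales} gives
\[
J(\omega_U)\geq\MM_*\log\frac\delta\va+\log2\sum_{r\leq\delta}\bigl(t_r-\mu_{\Ga_r}(\R^3\setminus U)\bigr)-C\ell.
\]
Since $\omega'\omega_U=0$, their sum is a test function, and its value is the sum of the two values. We apply Lemma \ref{square} and \eqref{collar} to it.

Finally, let $\bar w$ be $w$ with its last entry replaced by $L^{-1/2}$. By \eqref{delta},
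\[
\Phi(\bar w)-\Phi(w)\leq C\log(\delta^2L)\leq\Bigl(\log2-\frac12\Bigr)\sum_{r\leq\delta}t_r+C.
\]
This proves \eqref{master}.
\end{proof}

\section{Proofs of the main theorems}\label{SecProofs}

\subsection{Proof of Theorem \ref{thmB}}
Sum \eqref{doubling} over dyadic values of $\va$ and use $\cE(\va)\leq C(L+1)$. This yields a sequence $\va_n\to0^+$ along which $\ell$ is bounded. By Proposition \ref{lower}, there is a charged tower $\cT_*$ with $F_{\cT_*}\leq\cE+C$ along a subsequence. Let $F=\MM_*L+\sum_{j\geq2}c_jL_j$ be its expansion from Lemma \ref{logs}.

For any charged tower $\cT$, Proposition \ref{upper} gives $\cE\leq F_\cT+C$. So $F\leq F_\cT+C$ along that subsequence. Both sides are finite combinations of the $L_j$ up to a bounded error. Hence
\begin{equation}
F(\va)\leq F_\cT(\va)+C\quad\text{for all small }\va.\label{best}
\end{equation}

Set $y(\va):=F(\va)-\cE(\va)$, so that $-C\leq y\leq CL$. We claim that $y\leq C\ell$ for all small $\va$. Otherwise $y/\ell\to+\infty$ along a sequence $\va_n\to0^+$, and then $\ell=o(L)$. Proposition \ref{lower} and \eqref{best} give $y\leq C\ell$ along a subsequence, which is a contradiction.

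Since $F(\va)-F(2\va)\leq C$, estimate \eqref{doubling} gives $\frac34\ell(\va)\leq y(2\va)-y(\va)+C$. Combining this with the claim, we obtain
\[
y(\va)\leq\frac C{C+1}\,y(2\va)+C
\]
for all small $\va$. By iteration $y$ is bounded, and then so is $\ell$. We have proved that
\begin{equation}
\cE(\va)=F(\va)+O(1),\qquad\ell(\va)\leq C.\label{done}
\end{equation}

Each minimal network $\Ga$ gives a charged tower of height zero, with $F_\cT=\MM_*L+\frac12\DD(\Ga)\log L$. By \eqref{best} and Lemma \ref{logs}, $c_2=\DD_*/2$. If $\DD_*$ is attained, then \eqref{best} forces $c_j=0$ for $j\geq3$. The converse is the last assertion of Lemma \ref{logs}. \qed

\subsection{Proof of Theorem \ref{thmA}}
By \eqref{done}, the potential energy is bounded, and Proposition \ref{lower} applies to any sequence $\va_n\to0^+$. We use the notation of its proof. Comparing \eqref{master} with Proposition \ref{upper}, we find
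\begin{equation}
\sum_{r\leq\delta}t_r+\int_\om(|\na u|-\omega'-\omega_U)^2\ud x\leq C+C\sum_{r\leq\delta}\mu_{\Ga_r}(\R^3\setminus U).\label{remainder}
\end{equation}

\smallskip
\noindent\textbf{Step 1. The weak $L^2$ bound.}
Take $U=\R^3$. Then $\sum_{r\leq\delta}t_r\leq C$, and $|\na u|$ is the sum of a test function and a function bounded in $L^2$. By \eqref{weak}, it is bounded in weak $L^2$ along the subsequence. The sequence was arbitrary, and Lemma \ref{apriori} covers $\va$ away from zero. This proves \eqref{uniform}.

\smallskip
\noindent\textbf{Step 2. All scales with small excess have the same limit.}
Let $r_n\leq\delta_n$ be scales with $t_{r_n}\to0$, and let $\Ga_n'$ be the cleaned network of $\Ga_{r_n}$. By Proposition \ref{existence}, a subsequence converges to a balanced graph $M'$. We claim that $M'=M_0$.

Take a point near which $M_0\cup M'$ is a segment and both weights are constant, one of them possibly zero. Fix a compact family, of positive measure, of small circles around this segment. By \eqref{cover}, for large $n$ one of them avoids $K^{C\delta_n}$. Both $\Ga_n$ and $\Ga_n'$ assign to it the same charge as $P$. Hence the two weights agree, which proves the claim.

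\smallskip
\noindent\textbf{Step 3. Energy away from $S_*:=M_0$.}
Let $U$ be a neighborhood of $M_0$. By Step 2, there is $t_0>0$ such that, for large $n$ and any $r\leq\delta$ with $t_r\leq t_0$, the cleaned network of $\Ga_r$ lies in $U$. For these scales, $\mu_{\Ga_r}(\R^3\setminus U)\leq t_r$. For the others, $\mu_{\Ga_r}(\R^3)\leq(1+\MM_*/t_0)t_r$. So the right-hand side of \eqref{remainder} is bounded. Outside $U^{C\delta}$, the function $\omega_U$ vanishes and $\omega'$ is bounded. This proves property (2).

\smallskip
\noindent\textbf{Step 4. The limiting measure.}
Let $\mu_*$ be the measure of $M_0$, let $U$ be open, and let $\eta>0$. By Steps 1 and 2, $\mu_{\Ga_r}(U)\geq\mu_*(U)-\eta$ for all but boundedly many scales $r\leq\delta$. Proposition \ref{scales}, Lemma \ref{square}, and \eqref{collar} give
\[
\liminf_{n\to\infty}L^{-1}E_\va(u,\om\cap U^{C\delta})\geq\mu_*(U).
\]
So any limit of the normalized energy measures is at least $\mu_*$. Both have mass $\MM_*$, and hence they are equal.

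\smallskip
\noindent\textbf{Step 5. The limiting map.}
By Step 3 and Proposition \ref{bounded}, a subsequence converges to a map $u_*$ with the stated regularity. By \eqref{uniform}, the convergence is strong in $W^{1,q}(\om)$ for $q<2$, and so the trace is $g$.

Let $e$ be an edge of $M_0$. The measure of its shell tends to infinity. So we can fix a compact family of circles in it that avoids $S_0$ and whose measure exceeds the bound in \eqref{discard}. For large $n$, one of these circles is not discarded. On it, $\Pi\circ u_{\va_n}$ has class $\sg_e^n$ and is uniformly close to $u_*$. The class of $u_*$ is the same on all meridians of $e$ avoiding $S_0$, since $S_0$ is locally finite. Thus $\sg_e^n$ equals this class for large $n$. We charge $\cT$ by one of these late terms, and we let $\Ga_*$ be the minimal network $M_0$. Properties (1)--(4) follow. \qed

\subsection{Proof of Theorem \ref{thmC}}
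Suppose that $\DD_*$ is attained. By Theorem \ref{thmB}, \eqref{master}, and \eqref{done}, we have $\Phi(\bar w)\leq\frac12\DD_*\log L+C$. Every $M_i(\bar w)$ is minimal, so
\[
\Phi(\bar w)\geq\tfrac12\DD_*\log L+(\DD(\Ga_*)-\DD_*)\log(1/\bar w_1).
\]
Since $\bar w_1\to0$, assertion (1) follows. We turn to the example.

\smallskip
\noindent\textbf{Step 1. The manifold.}
Identify the fundamental group of $\cN=\mathbb T^2\times\Ss^2$ with the lattice $\Z\times\frac12\Z$ in the plane $\R^2\times\{0\}$. Let $|\sg|$ be the Euclidean norm, and set
\[
\sg_1=(1,0),\qquad\sg_2=(0,\tfrac12),\qquad\sg_3=(1,1),\qquad\sg_4=(1,-1).
\]
Represent these primitive classes by disjoint embedded tubes $\Ss^1\times B_2$. Take a metric that is a product on the tubes, with circle factors of length $(4\pi|\sg_j|)^{1/2}$. Multiply it by a smooth function, at least $1$, that equals $1$ on the cores and equals a large constant $J$ outside the tubes $\Ss^1\times B_1$.

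We have $E_{\min}(\sg)\geq c|\sg|^2$ with $c$ independent of $J$. A non-contractible loop that does not stay in one tube has length at least $c\sqrt J$. For large $J$, it follows that $E_{\min}(n\sg_j)=n^2|\sg_j|$ for $|n|\leq2$, and that $E_{\min}(\sg)>|\sg|$ for every non-zero $\sg$ other than the $\pm\sg_j$. Hence $|\sg|_*\geq|\sg|$, with equality exactly for the multiples of the $\sg_j$. Embed $\cN$ isometrically in some $\R^m$, and take a potential satisfying (H1)--(H3).

\smallskip
\noindent\textbf{Step 2. The minimal networks.}
Let $\om=B_{\sqrt5}$ and $\cA=\{(\pm2,\pm1,0)\}$. At $a\in\cA$, prescribe the outgoing charge $\sg_a=(\pm1,\pm1)$, with the same signs as $a$. These charges add up to zero, so data as in Definition \ref{data} exist. Since $G$ is Abelian, the networks are the graphs with oriented charges satisfying Kirchhoff's law. For edges $e=[p_e,q_e]$, we get
\[
\MM(\Ga)\geq\sum_e\sg_e\cdot(q_e-p_e)=\sum_a\sg_a\cdot a=12.
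\]
Equality holds exactly when each non-trivial charge is a multiple of some $\sg_j$ and points along its edge.

For $\lambda\in[0,1]$, let $Q_\lambda$ be the boundary of the rectangle with corners $(\pm(1+\lambda),\pm\lambda)$, joined to $\cA$ by four diagonal segments. Give the horizontal sides the charge $\sg_1$, the vertical sides $2\sg_2$, and the diagonal segments $\sg_3$ and $\sg_4$. In $Q_0$, the horizontal sides merge into one edge of charge $2\sg_1$. These networks are minimal, and
\[
\DD(Q_\lambda)=4\lambda\quad\text{for }\lambda>0,\qquad\DD(Q_0)=4.
\]

There are no others, up to trivial edges. To see this, we use the usual duality for plane tropical curves \cite{Mik05}. A minimal network is planar. Prolonged by the half-lines $a+\R_+\sg_a$, it is balanced everywhere. So it is the corner locus of a convex piecewise affine function whose gradient jumps by the charges rotated through a right angle. After adding an affine function, this function is $\max\{|x_1|-1,|x_2|\}$ near infinity. Its gradients therefore lie in $(\frac12\Z\times\Z)\cap\{|\xi_1|+|\xi_2|\leq1\}$. Besides the four corners, the candidates are $0$ and $(\pm\frac12,0)$. From $(\pm\frac12,0)$, the only allowed jumps that stay in this set are horizontal, so no bounded region has this gradient. Hence the function is $\max\{|x_1|-1,|x_2|,\lambda\}$, and the network is $Q_\lambda$.

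\smallskip
\noindent\textbf{Step 3. The energy.}
The tower with $M_0=Q_0$ and $M_1(w)=Q_{w_1}$ has $\Phi(w)=4\log(1/w_1)+4w_1\log(w_1\sqrt L)$. Taking $w_1=1/\log L$ gives $\cE(\va)\leq12L+4\log\log L+C$.

Conversely, take the tower and the parameters of Proposition \ref{lower}, and write $M_i(\bar w)=Q_{\lambda_i}$. If all the $\lambda_i$ vanish, then $\Phi(\bar w)=2\log L$. Otherwise, let $j$ be the first index with $\lambda_j>0$. The size of $M_j(\bar w)$ is at least $c\bar w_j$, and the later levels lie within $o(\bar w_j)$ of it. So $\lambda_i\geq c\bar w_j$ for $i\geq j$, and
\[
\Phi(\bar w)\geq4\log(1/\bar w_j)+c\bar w_j\log(\bar w_j\sqrt L)\geq4\log\log L-C.
\]
By \eqref{master} and \eqref{done}, this gives the matching lower bound along a subsequence of any sequence, and hence for all small $\va$. Assertion (2) follows. \qed

\begin{thebibliography}{CFW26b}
\bibitem[AA76]{AA76} W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, \emph{Invent. Math.} 34 (1976).
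\bibitem[ABO05]{ABO05} G. Alberti, S. Baldo, and G. Orlandi, Variational convergence for functionals of Ginzburg--Landau type, \emph{Indiana Univ. Math. J.} 54 (2005).
\bibitem[BBH94]{BBH94} F. Bethuel, H. Brezis, and F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, 1994.
\bibitem[BBM04]{BBM04} J. Bourgain, H. Brezis, and P. Mironescu, $H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation, \emph{Publ. Math. IH\'ES} 99 (2004).
\bibitem[BBO01]{BBO01} F. Bethuel, H. Brezis, and G. Orlandi, Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions, \emph{J. Funct. Anal.} 186 (2001).
\bibitem[BC07]{BC07} F. Bethuel and D. Chiron, Some questions related to the lifting problem in Sobolev spaces, \emph{Contemp. Math.} 446 (2007).
\bibitem[BSV25]{BSV25} B. Bulanyi, J. Van Schaftingen, and B. Van Vaerenbergh, Limiting behavior of minimizing $p$-harmonic maps in 3d as $p$ goes to $2$ with finite fundamental group, arXiv:2401.03583.
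\bibitem[Can17]{Can17} G. Canevari, Line defects in the small elastic constant limit of a three-dimensional Landau--de Gennes model, \emph{Arch. Ration. Mech. Anal.} 223 (2017).
\bibitem[CFW26a]{CFW26a} G. Canevari, H. Fu, and W. Wang, Asymptotics of minimizers for Ginzburg--Landau-type functionals in high dimensions, arXiv:2605.04442.
\bibitem[CFW26b]{CFW26b} G. Canevari, H. Fu, and W. Wang, Singular limits for three-dimensional global minimizers of Ginzburg--Landau-type functionals: uniform estimates and singular sets, arXiv:2606.27691.
\bibitem[CJ17]{CJ17} A. Contreras and R. L. Jerrard, Nearly parallel vortex filaments in the 3D Ginzburg--Landau equations, \emph{Geom. Funct. Anal.} 27 (2017).
\bibitem[CL22]{CL22} A. Contreras and X. Lamy, Singular perturbation of manifold-valued maps with anisotropic energy, \emph{Anal. PDE} 15 (2022).
\bibitem[CO21]{CO21} G. Canevari and G. Orlandi, Topological singular set of vector-valued maps, II: $\Ga$-convergence for Ginzburg--Landau type functionals, \emph{Arch. Ration. Mech. Anal.} 241 (2021).
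\bibitem[dPF98]{dPF98} M. del Pino and P. Felmer, On the basic concentration estimate for the Ginzburg--Landau equation, \emph{Differential Integral Equations} 11 (1998).
\bibitem[Jer99]{Jer99} R. L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, \emph{SIAM J. Math. Anal.} 30 (1999).
\bibitem[Jon90]{Jon90} P. W. Jones, Rectifiable sets and the traveling salesman problem, \emph{Invent. Math.} 102 (1990).
\bibitem[LR99]{LR99} F. Lin and T. Rivi\`ere, Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents, \emph{J. Eur. Math. Soc.} 1 (1999); erratum, 2 (2000).
\bibitem[Mer79]{Mer79} N. D. Mermin, The topological theory of defects in ordered media, \emph{Rev. Modern Phys.} 51 (1979).
\bibitem[Mik05]{Mik05} G. Mikhalkin, Enumerative tropical algebraic geometry in $\R^2$, \emph{J. Amer. Math. Soc.} 18 (2005).
\bibitem[MRS21]{MRS21} A. Monteil, R. Rodiac, and J. Van Schaftingen, Ginzburg--Landau relaxation for harmonic maps on planar domains into a general compact vacuum manifold, \emph{Arch. Ration. Mech. Anal.} 242 (2021).
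\bibitem[MRS22]{MRS22} A. Monteil, R. Rodiac, and J. Van Schaftingen, Renormalised energies and renormalisable singular harmonic maps into a compact manifold on planar domains, \emph{Math. Ann.} 383 (2022).
\bibitem[Oki92]{Oki92} K. Okikiolu, Characterization of subsets of rectifiable curves in $\R^n$, \emph{J. London Math. Soc.} 46 (1992).
\bibitem[Riv96]{Riv96} T. Rivi\`ere, Line vortices in the $U(1)$-Higgs model, \emph{ESAIM Control Optim. Calc. Var.} 1 (1996).
\bibitem[Rom19]{Rom19} C. Rom\'an, Three dimensional vortex approximation construction and $\va$-level estimates for the Ginzburg--Landau functional, \emph{Arch. Ration. Mech. Anal.} 231 (2019).
\bibitem[RSS25]{RSS25} C. Rom\'an, E. Sandier, and S. Serfaty, Vortex lines interaction in the three-dimensional magnetic Ginzburg--Landau model, arXiv:2510.14910.
\bibitem[San98]{San98} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} 152 (1998).
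\bibitem[ST08]{ST08} S. Serfaty and I. Tice, Lorentz space estimates for the Ginzburg--Landau energy, \emph{J. Funct. Anal.} 254 (2008).
\bibitem[SU82]{SU82} R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, \emph{J. Differential Geom.} 17 (1982).
\bibitem[WZ24]{WZ24} W. Wang and Z. Zhang, Landau--de Gennes model with sextic potentials: asymptotic behavior of minimizers, preprint, 2024.
\end{thebibliography}

\end{document}
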